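\documentclass[12pt]{amsart}

\usepackage{latexsym,amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\BA}{{\mathbb {A}}}
\newcommand{\BC}{{\mathbb {C}}}
\newcommand{\BQ}{{\mathbb {Q}}}
\newcommand{\CL}{{\mathcal {L}}}
\newcommand{\CO}{{\mathcal {O}}}
\newcommand{\CS}{{\mathcal {S}}}
\newcommand{\CT}{{\mathcal {T}}}
\newcommand{\CW}{{\mathcal {W}}}
\newcommand{\HO}{{\widehat{\mathcal {O}}}}
\newcommand{\Fq}{{\mathfrak {q}}}
\newcommand{\Fp}{{\mathfrak {p}}}
\newcommand{\bs}{\backslash}
\newcommand{\RE}{{\mathrm{Re}}\,}
\newcommand{\vol}{{\mathrm{vol}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Self-dual twists]{A converse theorem for $GL_n$ with self-dual twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

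\begin{abstract}
We prove that, over any number field, an Euler product of degree $n$ is automorphic as soon as its twists by the self-dual cuspidal representations of symplectic type, of one suitable rank, are nice. The components of the twisting representations at the bad places may be fixed in advance.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with adele ring $\BA$, and let $\pi$ be an irreducible admissible representation of $GL_n(\BA)$ whose Euler product converges in a half-plane. If $\tau$ is a cuspidal automorphic representation of $GL_m(\BA)$, one calls $L(s,\pi\times\tau)$ \emph{nice} when it is entire, bounded in vertical strips, and has the expected functional equation. A converse theorem names a set of $\tau$ whose niceness forces $\pi$ to be automorphic.

Suppose the central character of $\pi$ is automorphic. For $n=2,3$ the idele class characters suffice (\cite{JL70}, \cite{JPSS79}). For $n\geq 3$, Cogdell and Piatetski-Shapiro showed that one may take all $\tau$ with $m\leq n-1$ (\cite{CPS94}), and later all $\tau$ with $m\leq n-2$ (\cite{CPS99}). Jacquet and Liu (\cite{JLiu16}) found a global proof of the second theorem. If $\tau$ is required to be unramified on a finite set $S$, one still obtains an automorphic representation which agrees with $\pi$ outside $S$, and this is the form used for functoriality (\cite{CKPSS04}). Later work allows poles (\cite{BK16}) and, for $n=2$, weakens the hypotheses on root numbers and on ramified twists (\cite{AK26}, \cite{LZ26}, \cite{BLZ26}).

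These theorems restrict the twists by rank or by ramification. In this paper we restrict them by a symmetry. We show that it is enough to twist by \emph{self-dual} representations. More precisely, fix an odd integer $N\geq \max(n,3)$. We use only the cuspidal representations of $GL_{2N}(\BA)$ which come from $SO_{2N+1}$, are spherical at infinity, and have prescribed supercuspidal components at the bad places. We conclude that $\pi$ agrees with an automorphic representation at all the good finite places (Theorem \ref{Main}). There are no twists by characters, and no hypothesis on the central character. Nothing need be known about $\pi$ at the bad finite places, so stability of $\gamma$-factors plays no part. As a consequence, general cases of functoriality are reduced to cases involving the generic spectrum of one classical group (Corollary \ref{Cor}). The price is the rank of the twists, which exceeds $n$. The theorem therefore says nothing about the conjecture, recalled in \cite{JLiu16}, that $m\leq [\frac n2]$ suffices.

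The usual proof inverts a spectral expansion on $GL_m$, and the self-dual forms are far too few for that. We average the functional equations over the cuspidal spectrum of $SO_{2N+1}$ instead. The resulting identity has one term for each rational maximal isotropic subspace. One of these terms is a Fourier series on $(F\bs\BA)^N$, whose coefficients are Whittaker series of the kind denoted $U_\xi$ in \cite{JLiu16}. Each of the other terms is concentrated near a rational affine hyperplane. This takes the place of the separability of functions in \cite{JLiu16}. The Hecke relations at one prime improve hyperplanes to points, and concentration near points yields an automorphic form.

Section 2 contains the statement and the results on $SO_{2N+1}$ that we use. In Section 3 we prove a criterion for automorphy which involves only $GL_n$. We verify this criterion in Section 4.

\section{Preliminaries and the main result}

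Fix a non-trivial character $\psi$ of $F\bs\BA$. Let $S_0$ be a finite set of finite places which contains the places above $2$ and those where $\psi$ is ramified. Let $S$ be the union of $S_0$ and the infinite places. We write $\BA=F_S\times\BA^S$, $g=g_Sg^S$, and $\HO=\prod_{v\notin S}\CO_v$.

For each $v\notin S_0$ let $\pi_v$ be an irreducible admissible representation of $GL_n(F_v)$. For $v\notin S$ we assume that $\pi_v$ is unramified, with Satake parameter $\alpha_v\in(\BC^\times)^n$, and that $q_v^{-\theta}\leq|\alpha_{v,i}|\leq q_v^{\theta}$ for some $\theta$ independent of $v$. We denote this collection by $\pi$.

A unitary cuspidal representation $\tau$ of $GL_{2N}(\BA)$ is \emph{symplectic} if its partial exterior square $L$-function has a pole at $s=1$. It is then self-dual. For each $v\in S_0$ we fix a supercuspidal representation $\tau_v^0$ of $GL_{2N}(F_v)$ with symplectic Langlands parameter. Let $\CT$ be the set of symplectic cuspidal $\tau$ which are spherical at the infinite places and satisfy $\tau_v\simeq\tau_v^0$ for $v\in S_0$. For $\tau\in\CT$ we define $L(s,\pi\times\tau)$ and $\epsilon(s,\pi\times\tau,\psi)$ as products over all $v\notin S_0$.

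\emph{Condition $\CS(n,N)$} is that there are $c_0\in\BC^\times$ and $b_0>0$ such that, for every $\tau\in\CT$, the function $L(s,\pi\times\tau)$ is entire, is bounded in vertical strips, and satisfies
\[ L(s,\pi\times\tau)=c_0\,b_0^s\,\epsilon(s,\pi\times\tau,\psi)\,L(1-s,\widetilde\pi\times\tau)\,.\]
Suppose that $\pi_v$ is also given for $v\in S_0$, and that $n<2N$. Then $L(s,\pi_v\times\tau_v^0)=1$, and $\epsilon(s,\pi_v\times\tau_v^0,\psi_v)$ is a monomial independent of $\tau$. So $\CS(n,N)$ holds if the complete $L$-functions are nice for $\tau\in\CT$.

\begin{theorem}\label{Main}
Let $N\geq\max(n,3)$ be odd, and suppose that condition $\CS(n,N)$ is satisfied. Then there are cuspidal automorphic representations $\rho_i$ of $GL_{n_i}(\BA)$, with $\sum n_i=n$, unramified outside $S$, such that $\alpha_v$ is the union of the Satake parameters of the $\rho_{i,v}$ for all $v\notin S$. In particular, there is an automorphic representation $\pi'$ of $GL_n(\BA)$ with $\pi'_v\simeq\pi_v$ for all $v\notin S$.
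\end{theorem}

The $\rho_i$ need not be unitary. One cannot ask that $\pi'$ be cuspidal, since every isobaric automorphic representation of $GL_n(\BA)$ unramified outside $S$ satisfies $\CS(n,N)$.

In the next statement a lift is an isobaric automorphic representation. It is \emph{strong} if it has the expected Langlands parameter at every place, and \emph{weak} if it has it at almost every place.

\begin{corollary}\label{Cor}
Let $N\geq3$ be odd.
\begin{enumerate}
\item Let $K/F$ be a finite extension. Suppose that every symplectic cuspidal representation of $GL_{2N}(\BA)$ has a strong base change to $K$. Then every cuspidal representation $\rho$ of $GL_m(\BA_K)$ with $m[K:F]\leq N$ has a weak automorphic induction to $F$.
\item Let $\rho'$ be a cuspidal representation of $GL_{m'}(\BA)$. Suppose that $\rho'\boxtimes\tau$ exists as a strong lift for every symplectic cuspidal representation $\tau$ of $GL_{2N}(\BA)$. Then $\rho\boxtimes\rho'$ exists as a weak lift for every cuspidal representation $\rho$ of $GL_m(\BA)$ with $mm'\leq N$.
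\end{enumerate}
\end{corollary}

\textsc{Proof:} Let $\pi$ be the collection of local lifts. Put into $S_0$ all the ramified places, and a place which splits completely in $K$ (resp. at which $\rho'$ is unramified). Looking at that place, we see that for $\tau\in\CT$ each cuspidal constituent of $\tau_K$ (resp. $\rho'\boxtimes\tau$) has rank divisible by $2N$. Its Rankin--Selberg $L$-function with $\rho$ is therefore nice, and $\CS(n,N)$ follows. \qed

\medskip

It is enough to prove the theorem for $n=N$. Indeed, for $z=0,1$, add $N-n$ copies of $|\cdot|^z$ to $\pi$. Since $L(s,\tau)$ is nice, the new collection satisfies $\CS(N,N)$, so it agrees outside $S$ with an isobaric sum $\Pi_z$. If we add $N-n$ copies of $|\cdot|$ to $\Pi_0$, and $N-n$ copies of the trivial character to $\Pi_1$, we get the same Satake parameters. By the classification theorem of Jacquet and Shalika (\cite{JS81}), the trivial character occurs at least $N-n$ times in $\Pi_0$, and we remove these summands. \emph{From now on $n=N$ is odd.}

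Let $V$ have the ordered basis $e_1,\dots,e_n,e_0,e_{-n},\dots,e_{-1}$, with the symmetric form $(e_i,e_j)=\delta_{i,-j}$. Let $G=SO(V)$, and let $H\simeq SO_{2n}$ be the stabilizer of $e_0$. Let $X$ be the span of $e_1,\dots,e_n$, whose elements we view as columns, and let $P$ be its stabilizer in $G$. The group $P$ acts trivially on $X^\perp/X$. For $g\in GL_n$ and $x\in X$ we set
\[ \mathbf m(g)=\begin{pmatrix} g&&\\&1&\\&&g^*\end{pmatrix},\qquad
\mathbf n(x)=\begin{pmatrix} I_n&x&-\frac12xx^\flat\\&1&-x^\flat\\&&I_n\end{pmatrix},\]
where $x^\flat=(x_n,\dots,x_1)$ and $g^*$ is determined by the condition $\mathbf m(g)\in G$. Let $U\subset G$ and $U_n\subset GL_n$ be the upper triangular unipotent subgroups, and put $U_H=U\cap H$. Then $U=\mathbf n(X)U_H$. We write $\psi$ also for the generic character $u\mapsto\psi(u_{1,2}+\dots+u_{n,n+1})$ of $U$, and for its restriction to $U_n$. Finally, let $\omega\in G$ exchange $e_n$ and $e_{-n}$, send $e_0$ to $-e_0$, and fix the other basis vectors.

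We use the transfer from $G$ to $GL_{2n}$ in the following form.

\begin{theorem}[\cite{CKPSS04}, \cite{GRS01}, \cite{JiS03}, \cite{JiS04}]\label{Transfer}
Let $\sigma$ be a globally generic cuspidal representation of $G(\BA)$. There is an isobaric sum $\tau$ of symplectic cuspidal representations, of total rank $2n$, such that $\tau_v$ is the local transfer of $\sigma_v$ for every $v$. The local transfer preserves Langlands parameters at infinite and unramified places, and twisted $\gamma$-factors at all finite places. Each $\tau_v^0$ is the local transfer of a generic supercuspidal representation $\sigma_v^0$.
\end{theorem}

In particular, if $\sigma$ is spherical at infinity and $\sigma_v\simeq\sigma_v^0$ for $v\in S_0$, then $\tau$ is cuspidal and belongs to $\CT$.

We next recall the local integrals for $G\times GL_n$ (\cite{GPSR87}, \cite{So93}). Let $v\notin S$ and $q=q_v$. Groups of integral points have volume $1$. For $\alpha\in(\BC^\times)^n$ let $W_\alpha$ be the spherical $\overline\psi$-Whittaker function on $GL_n(F_v)$ with parameter $\alpha$ and $W_\alpha(I_n)=1$. Let $f_\alpha$ be the function on $H(F_v)$ which is right invariant under $H(\CO_v)$, is left invariant under the unipotent radical of $P\cap H$, and satisfies
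\[ f_\alpha(\mathbf m(g))=|\det g|^{(n-1)/2}\,W_\alpha(g)\,.\]
Let $\sigma_v$ be an irreducible unitary generic representation of $G(F_v)$ with transfer $\tau_v$. For $W$ in its $\psi$-Whittaker model and $\alpha$ small, we put
\[ \Xi(W,\alpha)=\frac{L(1,\wedge^2\alpha)}{L(\frac12,\alpha\times\tau_v)}\int_{U_H(F_v)\bs H(F_v)}W(h)f_\alpha(h)\,dh\,.\]
We set $W^\omega(g)=W(g\omega)$. The next lemma comes from the theory of newforms (see \cite{Ts13}, \cite{Ch22}). We indicate how it follows from the local functional equation.

\begin{lemma}\label{Local}
The function $\Xi(W,\alpha)$ is a Laurent polynomial in $\alpha$. It equals $1$ if $W$ is spherical and $W(1)=1$. Moreover
\begin{equation}\label{LFE}
\Xi(W^\omega,\alpha^{-1})=\epsilon(\tfrac12,\alpha\times\tau_v,\psi_v)\,\Xi(W,\alpha)\,.
\end{equation}
\end{lemma}

\textsc{Proof:} The unramified computation is in \cite{GPSR87} and \cite{So93}. Suppose first that all $|\alpha_i|=1$. Then $\Xi(W,\alpha q^{-s})$ is rational in $q^{-s}$. We apply the functional equation of \cite{So93} to the spherical section, on which the intertwining operator is given by the formula of Gindikin and Karpelevich. Its $\gamma$-factor is that of Shahidi (\cite{So00}, \cite{Ka15}), hence that of $\alpha\times\tau_v$. This gives \eqref{LFE} for $\alpha q^{-s}$. The element $\omega$ occurs because $n$ is odd: the intertwining operator passes to the other class of Siegel parabolic subgroups of $H$.

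The exponents of $\sigma_v$ have absolute value less than $\frac12$ (\cite{LMT04}). By \cite{LM09} there is then $\vartheta<\frac12$ such that, for $a$ diagonal and $k\in G(\CO_v)$,
\[ |W(\mathbf m(a)k)|\ll\delta_G(a)^{1/2}|\det a|^{-\vartheta}\,.\]
Here $\delta_G$ is the module of the Borel subgroup, and the $|a_i|$ are bounded on the support. Since $\delta_G=\delta_H|\det|$, the integral defining $\Xi(W,\alpha q^{-s})$ converges for $\RE s\geq0$. The same holds for $W^\omega$ and $\alpha^{-1}$. By \eqref{LFE}, $\Xi(W,\alpha q^{-s})$ has no pole, so it is a Laurent polynomial in $q^{-s}$.

Now write $\Xi(W,\alpha)=\sum_{j\geq j_0}\Xi_j(W,\alpha)$, where $\Xi_j$ is a homogeneous Laurent polynomial of degree $j$, and do the same for $W^\omega$. We have shown that \eqref{LFE} holds degree by degree on the unit torus, which is Zariski dense. Hence $\Xi_j=0$ for large $j$, and \eqref{LFE} holds for all $\alpha$. \qed

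\section{Resonances}

For an invertible adelic matrix $g$ we put
\[ \|g\|=2\prod_v\max_{i,j}\big(1,|g_{ij}|_v,|(g^{-1})_{ij}|_v\big)\,.\]
The letter $\Fq$ denotes a non-zero proper ideal of the ring $\CO_S$ of $S$-integers, and $Q$ denotes its index. The letter $C$ denotes a positive constant which depends only on the fixed data and may change from line to line. If it also depends on a parameter $A$, we write $C_A$.

Let $c$ be a non-zero continuous function on $GL_n(F_S)$ such that $c(ug)=\overline\psi(u)c(g)$ for $u\in U_n(F_S)$. Put
\[ \CW(g)=c(g_S)\prod_{v\notin S}W_{\alpha_v}(g_v)\,.\]
For a row vector $\xi\in F^n$ we set
\[ U(\xi,g)=\sum_{\delta}\CW(\delta g)\,,\]
where $\delta$ runs over the elements of $U_n(F)\bs GL_n(F)$ with last row $\xi$. Then
\begin{equation}\label{Equiv}
U(\xi,\gamma g)=U(\xi\gamma,g)\,,\qquad\gamma\in GL_n(F)\,.
\end{equation}
For $\xi=(0,\dots,0,1)$ this is the usual series over the mirabolic subgroup. Its Whittaker coefficient is $\CW$, so it is not identically zero.

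Let $\CL$ be a compact open $\HO$-submodule of $(\BA^S)^n$. For a column $x\in\BA^n$ we define
\[ \Theta_g(x;\CL)=\sum_{\xi\in F^n,\ \xi\CL\subset\HO}U(\xi,g)\,\overline\psi(\xi x)\,.\]
We write $\Theta_g(x;\Fq)$ when $\CL=\Fq\HO^n$. If $\CL'\subset\CL$, then $\Theta_g(x;\CL)$ is the mean of $\Theta_g(x';\CL')$ over $x'\in x+\CL$. By \eqref{Equiv} we have $\Theta_{\gamma g}(x;\CL)=\Theta_g(\gamma^{-1}x;\gamma^{-1}\CL)$.

For $R\geq2$ let $D_R$ be the set of $y\in F_S$ with $|y|_v\leq R$ for all $v\in S$. An \emph{$(R,\Fq)$-resonance} of $x$ is a row $\xi$ of algebraic integers of $F$, all lying in $D_R$, such that
\[ \xi x\in F+(D_R\times\Fq\HO)\,.\]
Let $E(x,R,\Fq)\subset F^n$ be the span of the resonances. It depends only on $x$ modulo $F^n+\Fq\HO^n$.

\begin{proposition}\label{Criterion}
Suppose that $c$ has the following two properties.
\begin{enumerate}
\item[(a)] The sum of $|\CW(\delta g)|$ over the $\delta$ whose last row has entries in $\Fq^{-1}$ converges locally uniformly in $g$, and is at most $(Q\|g\|)^C$.
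\item[(b)] If $E(x,R,\Fq)=0$, then for every $A>0$
\begin{equation}\label{Small}
|\Theta_g(x;\Fq)|\leq Q^C\,\|g\|^{C_A}\,R^{-A}\,.
\end{equation}
\end{enumerate}
Then the conclusion of Theorem \ref{Main} holds.
\end{proposition}

We assume (a) and (b) for the rest of this section. For $\xi\neq0$ put
\[ h_g(\xi)=|\det g|^{-1/n}\prod_v\|\xi g_v\|_v\,,\qquad \mu(g)=\inf_{\xi\neq0}h_g(\xi)\,.\]
Here $\|\cdot\|_v$ is the maximum norm at finite places, the Euclidean norm at real places, and the square of the Hermitian norm at complex places. We have $\mu(g)\geq\|g\|^{-C}$. By Hadamard's inequality and the product formula, the $\xi$ with $h_g(\xi)<1$ span a proper subspace of $F^n$.

Fix a place $\Fp\notin S$, with uniformizer $\varpi$ and residue field of order $q$. The next lemma stretches a given subspace without moving $g$ far into the cusp. The way in which the cusp is avoided is modelled on the recurrence arguments of Eskin and Margulis (\cite{EM04}).

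\begin{lemma}\label{Step}
There are constants $b,J\geq1$ with the following property. Given $g,x,\CL$ and a proper subspace $E$ of $F^n$, there is $g_1$ such that
\[ |\Theta_g(x;\CL)|\leq b\,|\Theta_{g_1}(x;\CL)|\,,\qquad \|g_1\|\leq q^J\|g\|\,,\]
\[ \mu(g_1)\geq\min(\mu(g),q^{-J})\,,\qquad h_{g_1}(\xi)\geq q^{1/n}h_g(\xi)\quad(0\neq\xi\in E)\,.\]
\end{lemma}

\textsc{Proof:} Let $I\subset GL_n(\CO_\Fp)$ consist of the matrices which are lower triangular modulo $\Fp$, and let $t=\mathrm{diag}(1,\varpi^{-1},\dots,\varpi^{-1})$. The function $W_{\alpha_\Fp}$ generates an admissible representation. On its finite dimensional space of $I$-fixed vectors, averaging over $ItI$ is an invertible operator, whose $j$-th power is averaging over $It^jI$. By the theorem of Cayley and Hamilton, there are constants $b_1,\dots,b_J$ such that, for every $k_0\in GL_n(\CO_\Fp)$,
\[ \Theta_g=\Theta_{gk_0}=\sum_{j=1}^Jb_j\int_I\Theta_{gk_0kt^j}\,dk\,.\]
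So the first two inequalities hold for some $g_1=gk_0kt^j$ with $k\in I$ and $1\leq j\leq J$.

Let $E'$ be the span of the $\xi$ with $h_g(\xi)<1$. The subspaces $Eg_\Fp$ and $E'g_\Fp$ have proper reductions modulo $\Fp$, and two proper subspaces never cover a vector space. We can therefore choose $k_0$ so that the reduction of $(1,0,\dots,0)k_0^{-1}$ lies in neither. Let $\xi\in E\cup E'$ be non-zero. After scaling $\xi g_\Fp k_0k$ to be primitive, one of its last $n-1$ entries is a unit. Thus $t^j$ multiplies its norm by $q^j$, and $h_{g_1}(\xi)=q^{j/n}h_g(\xi)$. For $\xi\notin E'$ we have $h_{g_1}(\xi)\geq q^{-j}h_g(\xi)\geq q^{-J}$. \qed

\begin{lemma}\label{Span}
The estimate \eqref{Small} holds, with other constants, whenever $E(x,R,\Fq)\neq F^n$.
\end{lemma}

\textsc{Proof:} Apply Lemma \ref{Step} $k$ times with $E=E(x,R,\Fq)$, and call the result $g_k$. Put $M=q^k\|g\|$. Since $\mu(g_k)\geq\|g\|^{-C}$, reduction theory gives
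\[ g_k=\gamma zg'\,,\qquad\gamma\in GL_n(F)\,,\qquad\|g'\|\leq\|g\|^C\,,\]
where $z$ is a scalar power of $\varpi$ at the place $\Fp$. Then $\|z\|$ and $\|\gamma\|$ are at most $M^C$. Choose a positive integer $d\leq M^C$ such that $d\gamma$ and $d\gamma^{-1}$ are integral. We have $d\Fq\HO^n\subset\gamma^{-1}\Fq\HO^n$. Hence there is $x'\in x+\Fq\HO^n$ with
\begin{equation}\label{Moved}
|\Theta_g(x;\Fq)|\leq M^C\,|\Theta_{g'}(\gamma^{-1}x';d\Fq)|\,.
\end{equation}

Suppose that $\xi'\neq0$ is an $(R',d\Fq)$-resonance of $\gamma^{-1}x'$. Then $\xi=d\xi'\gamma^{-1}$ is an $(R'M^{C_1},\Fq)$-resonance of $x$, for a constant $C_1$. If $R'M^{C_1}\leq R$, then $\xi\in E$, and so
\[ q^{k/n}\mu(g)\leq h_{g_k}(\xi)=h_{g'}(\xi')\leq(R'\|g\|)^C\,.\]
This forces $q^k\leq(R'\|g\|)^{C_2}$ for a constant $C_2$.

Now put $\eta^{-1}=1+C_1(2C_2+1)$ and $R'=R^\eta$. If $R'<q\|g\|$, the estimate follows from (a). Otherwise let $k$ be the least integer with $q^k>R'^{\,2C_2}$. Then $M\leq R'^{\,2C_2+1}$, so that $R'M^{C_1}\leq R$, and no such $\xi'$ exists. By (b), the right side of \eqref{Moved} is at most $Q^C\|g\|^{C_A}R^{C-\eta A}$. Since $A$ is arbitrary, the lemma follows. \qed

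\medskip

Put $\varepsilon^{-1}=8(|S|+[F:\BQ])$. By the product formula, the following holds for large $Q$.
\begin{equation}\label{Rigid}
\begin{split}
&\text{If }y,y'\in D_{Q^{2\varepsilon}}^n\text{, if }z\in d^{-1}\Fq\HO^n\text{ for an integer }1\leq d\leq Q^{2\varepsilon},\\
&\text{and if }(y-y',z)\in F^n\text{, then }y=y'\text{ and }z=0.
\end{split}
\end{equation}
We set $\Omega_\Fq=F^n+(D_{Q^\varepsilon}^n\times\Fq\HO^n)$.

\begin{lemma}\label{Points}
If $Q$ is large and $x\notin\Omega_\Fq$, then $|\Theta_g(x;\Fq)|\leq\|g\|^CQ^{-2}$.
\end{lemma}

\textsc{Proof:} Let $\Fq'$ have index at most $Q^2$. If $E(x,R,\Fq')=F^n$, we invert a matrix formed of $n$ independent resonances. Taking for $R$ a small fixed power of $Q$, we find that
\begin{equation}\label{Near}
x\in F^n+(D_{Q^\varepsilon}^n\times d^{-1}\Fq'\HO^n)\quad\text{for an integer }1\leq d\leq Q^\varepsilon\,.
\end{equation}
By Lemma \ref{Span}, with $A$ large and fixed, we have $|\Theta_g(x;\Fq')|\leq\|g\|^CQ^{-2}$ unless \eqref{Near} holds.

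It remains to treat $x=(y,z)$ with $y\in D_{Q^\varepsilon}^n$, $z\in d^{-1}\Fq\HO^n$, $d\leq Q^\varepsilon$ and $z\notin\Fq\HO^n$. There is a prime $\mathfrak l$ of $\CO_S$ dividing $d$ such that $z_{\mathfrak l}\notin\Fq\CO_{\mathfrak l}^n$. Its norm is at most $Q^{1/2}$, so some power $\mathfrak l^k$ has norm between $Q^{1/2}$ and $Q$. Put $\Fq'=\Fq\mathfrak l^k$.

Suppose that some $x'=(y,z')\in x+\Fq\HO^n$ satisfies \eqref{Near} for $\Fq'$, with an integer $d'$. By \eqref{Rigid}, applied with $dd'$, we get $z'\in d'^{-1}\Fq'\HO^n$. As $|d'|_{\mathfrak l}^{-1}\leq Q^{1/2}$, this gives $z'_{\mathfrak l}\in\Fq\CO_{\mathfrak l}^n$, a contradiction. So the bound holds for every $\Theta_g(x';\Fq')$, and hence for their mean. \qed

\begin{lemma}\label{Cont}
The function $U(\xi,g)$ extends to a continuous function on $F_S^n\times GL_n(\BA)$, and $|U(\xi,g)|\leq\|g\|^C$.
\end{lemma}

\textsc{Proof:} Normalize the measures so that $\HO$ and $F\bs\BA$ have volume $1$. For $\xi\in F_S^n$ put
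\[ U_\Fq(\xi,g)=\int_{D_{Q^\varepsilon}^n}Q^{-n}\,\Theta_g((y,0);\Fq)\,\psi(\xi y)\,dy\,.\]
This is a continuous function. Suppose that $\xi\in F^n$ has entries in $\Fq^{-1}$. Then $U(\xi,g)$ is a Fourier coefficient of $\Theta_g(\cdot\,;\Fq)$. By \eqref{Rigid} and Lemma \ref{Points}, it differs from $U_\Fq(\xi,g)$ by at most $\|g\|^CQ^{-2}$.

Let $\Fq'\subset\Fq$ have index $Q'\leq Q^2$. For $y\in D_{Q'^\varepsilon}^n$ we have
\[ Q^{-n}\Theta_g((y,0);\Fq)=Q'^{-n}\sum_{z\in\Fq\HO^n/\Fq'\HO^n}\Theta_g((y,z);\Fq')\,.\]
By \eqref{Rigid}, $(y,z)\notin\Omega_{\Fq'}$ when the class of $z$ is non-zero, and $(y,0)\notin\Omega_\Fq$ when $y\notin D_{Q^\varepsilon}^n$. The volume of $D_{Q'^\varepsilon}^n$ is at most $Q^n$. Lemma \ref{Points} therefore gives
\[ |U_\Fq(\xi,g)-U_{\Fq'}(\xi,g)|\leq\|g\|^CQ^{-2}\qquad(\xi\in F_S^n)\,.\]
We apply this to the ideals $j!\,\CO_S$ for large $j$. The functions $U_\Fq$ converge locally uniformly, and their limit is the required extension. \qed

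\medskip

\textsc{Proof of Proposition \ref{Criterion}:} Since $F^n$ is dense in $F_S^n$, the relation \eqref{Equiv} holds for all $\xi\in F_S^n$. For the same reason, each $U(\xi,\cdot)$ is right invariant under $GL_n(\HO)$ and has the Hecke eigenvalues of $\pi_v$ for $v\notin S$. For a suitable $\xi_0\in F_S^n$, the function
\[ \phi(g)=U(\xi_0g_S^{-1},g)\]
is non-zero. It is continuous, of moderate growth, left invariant under $GL_n(F)$, and has the same Hecke eigenvalues. After a convolution at $S$ we may assume that it is smooth.

By Langlands' lemma (\cite[I.3.4]{MW95}), some constant term of $\phi$ is not orthogonal to the cusp forms. Thus there are a Levi subgroup $L=\prod_{i=1}^rGL_{n_i}$, a form $\phi_0$ in a unitary cuspidal representation $\otimes\rho_i'$ of $L(\BA)$, and $k\in GL_n(F_S)$, such that
\[ p(a)=\int_{L(F)\bs L(\BA)^1}\phi_L(alk)\,\overline{\phi_0(l)}\,dl\]
is not identically zero. Here $\phi_L$ is the normalized constant term, and $a$ runs over the usual central complement to $L(\BA)^1$. We identify this complement with $\mathbb R^r$ by the functions $\log|\det a_i|$. We may assume that $\phi_0$ is invariant under it and under $L(\HO)$.

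Let $v\notin S$, let $\beta_i$ be the Satake parameter of $\rho'_{i,v}$, and let $T_{v,i}$ be translation by $-\log q_v$ in the $i$-th coordinate. The Hecke relations for $\phi$ say that
\[ f(\beta_1T_{v,1},\dots,\beta_rT_{v,r})\,p=f(\alpha_v)\,p\]
for every symmetric Laurent polynomial $f$ in $n$ variables. Each $T_{v,i}^{\pm1}$ is integral over the ring of these operators. Take two places of different residual characteristics. The corresponding translations generate a dense subgroup of $\mathbb R^r$, and the translates of $p$ under this subgroup span a finite dimensional space. By continuity, this space is stable under $\mathbb R^r$, so it contains an exponential $\prod|\det a_i|^{z_i}$. The exponential satisfies the same relations as $p$, for all $v\notin S$. We take $\rho_i=\rho_i'\otimes|\det|^{z_i}$. \qed

\section{Proof of Theorem \ref{Main}}

We construct a function $c$ which satisfies (a) and (b). As in \cite[Section 5]{Sh90}, we use Poincar\'e series made from supercuspidal matrix coefficients.

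A spherical representation of $G(F_\infty)$ has a parameter $\nu=(\nu_{v,i})$, where $v\mid\infty$ and $1\leq i\leq n$. For its transfer, the archimedean factor of $L(s,\pi\times\tau)$ is
\[ L_\infty(s,\pi,\nu)=\prod_{v,i}L(s+\nu_{v,i},\pi_v)\,L(s-\nu_{v,i},\pi_v)\,.\]
The archimedean $\epsilon$-factor is a monomial independent of $\nu$. Let $e(s)$ be the value at $\frac12+s$ of its product with the monomial in $\CS(n,n)$. Put
\[ h^+(s,\nu)=\frac{\exp(s^2+\sum\nu_{v,i}^2)}{L_\infty(\frac12-s,\widetilde\pi,\nu)}\,,\qquad
h^-(s,\nu)=e(s)\,\frac{\exp(s^2+\sum\nu_{v,i}^2)}{L_\infty(\frac12+s,\pi,\nu)}\,.\]
These functions are entire and Weyl invariant, and they decrease rapidly when the real parts of $s$ and $\nu$ are bounded. By the theorem of Trombi and Varadarajan on the $L^p$ Schwartz spaces, $0<p\leq2$ (see \cite{An91}), they are the spherical transforms of bi-$K_\infty$-invariant functions $k_s^\pm$. These are holomorphic in $s$, and in any vertical strip they satisfy
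\begin{equation}\label{Decay}
|k_s^\pm(g)|\ll_A(1+|s|)^{-2}\|g\|^{-A}\quad\text{for all }A\,.
\end{equation}

For $v\in S_0$ let $\varphi_v$ be a matrix coefficient of $\sigma_v^0$ with
\[\int_{U(F_v)}\varphi_v(u)\overline\psi(u)\,du\neq0\,.\]
It exists because $\sigma_v^0$ is generic and supercuspidal. Let $K(\Fq)\subset G(\HO)$ be the principal congruence subgroup of level $\Fq$. Set $\varphi_{s,S}^\pm=k_s^\pm\prod_{v\in S_0}\varphi_v$ and $\varphi_s^\pm=\varphi_{s,S}^\pm\cdot1_{K(\Fq)}$. For $y\in G(\BA)$ put
\[ \Phi_s^\pm(g)=\sum_{\gamma\in G(F)}\varphi_s^\pm(y^{-1}\gamma g)\,.\]
These functions are cuspidal. Their spectral expansions have the form
\begin{equation}\label{Spec}
\Phi_s^\pm=\sum_\sigma h^\pm(s,\nu_\sigma)\,\Phi_\sigma\,,
\end{equation}
where $\Phi_\sigma\in\sigma$ is independent of $s$ and of the sign. Each $\sigma$ which occurs is spherical at infinity, and $\sigma_v\simeq\sigma_v^0$ for $v\in S_0$. The level being fixed, the sum of $\sup|\Phi_\sigma|$ over $|\nu_\sigma|\leq Y$ grows polynomially in $Y$.

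For a bounded function $\Phi$ on $G(F)\bs G(\BA)/K(\Fq)$, with Whittaker coefficient $W_\Phi$, define
\[ Z^+(s,\Phi)=\int W_\Phi(h)f_s^+(h)\,dh\,,\qquad Z^-(s,\Phi)=\int W_\Phi(h\omega^S)f_s^-(h)\,dh\,.\]
The integrals are over $U_H(\BA^S)\bs H(\BA^S)$, and
\[ f_s^\pm=\prod_{v\notin S}L(1,\wedge^2\beta_v)\,f_{\beta_v}\,,\qquad\beta_v=(\alpha_vq_v^{-s})^{\pm1}\,.\]

To discuss convergence, we write the Iwasawa decomposition of $g\in G(\BA)$ as $g=u\,\mathbf m(a)k$, with $a=a(g)$ diagonal. We put $\Delta(g)=|\det a|=\Delta_S\Delta^S$. A Whittaker function which is right invariant under $K(\Fq)$ vanishes unless $|a_i|_v\leq|\Fq|_v^{-n}$ for all $i$ and all $v\notin S$. On this set we have
\begin{equation}\label{Gauge}
\|a^S\|\leq Q^C/\Delta^S\,.
\end{equation}
Shintani's formula gives $|\prod W_{\alpha_v^{\pm1}}(a_v)|\leq\|a^S\|^C$. So there is $s_0$, independent of $\Fq$, such that $Z^\pm$ converges absolutely for $\pm\RE s\geq s_0$. On each such vertical line it is $O_\Fq(\sup|\Phi|)$.

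\begin{lemma}\label{Identity}
For every $t>0$,
\[ \int_{\RE s=s_0}Z^+(s,\Phi_s^+)\,t^s\,ds=\int_{\RE s=-s_0}Z^-(s,\Phi_s^-)\,t^s\,ds\,.\]
\end{lemma}

\textsc{Proof:} We may insert \eqref{Spec} on both sides and treat one $\sigma$ at a time. Only globally generic $\sigma$ contribute, and their transfers $\tau$ lie in $\CT$ by Theorem \ref{Transfer}. On $G(\BA^S)$ the function $W_{\Phi_\sigma}$ is a finite sum of products of local Whittaker functions. By Lemma \ref{Local} there is an entire function $\Xi(s)$, bounded in vertical strips, such that
\begin{align*}
Z^+(s,\Phi_\sigma)&=\Xi(s)\,L^S(\tfrac12+s,\pi\times\tau)\,,\\
Z^-(s,\Phi_\sigma)&=\Xi(s)\,\epsilon^S(\tfrac12+s,\pi\times\tau,\psi)\,L^S(\tfrac12-s,\widetilde\pi\times\tau)\,.
\end{align*}
By $\CS(n,n)$, the two functions $h^\pm(s,\nu_\sigma)Z^\pm(s,\Phi_\sigma)$ continue to the same entire function. It decreases rapidly in vertical strips, so we may move the line of integration. \qed

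\medskip

We now unfold. For $g\in G(\BA)$ put $\lambda_s^\pm(g)=c_s^\pm(g_S)\ell_s^\pm(g^S)$, where
\begin{align*}
c_s^\pm(g)&=\int_{U(F_S)}\varphi_{s,S}^\pm(g^{-1}u)\,\overline\psi(u)\,du\,,\\
\ell_s^+(g)&=\int_{X(\BA^S)}\int_{H(\BA^S)}1_{K(\Fq)}(g^{-1}\mathbf n(x)h)\,\overline\psi(x_n)\,f_s^+(h)\,dh\,dx\,.
\end{align*}
The function $\ell_s^-$ is defined in the same way, with $f_s^-$ and with $g^{-1}\mathbf n(x)h\omega^S$. These functions transform on the left under $U$ by $\overline\psi$. Since $U=\mathbf n(X)U_H$, we have
\[ Z^\pm(s,\Phi_s^\pm)=\sum_{\gamma\in U(F)\bs G(F)}\lambda_s^\pm(\gamma y)\,.\]
The estimates in the next proof justify the exchange of the sum with the integral over $h$. Let
\[ \lambda^\pm(g,t)=\int_{\pm\RE s=B}\lambda_s^\pm(g)\,t^s\,ds\,,\]
which is independent of $B\geq s_0$. Lemma \ref{Identity} becomes
\begin{equation}\label{Geom}
\sum_{\gamma\in U(F)\bs G(F)}\lambda^+(\gamma y,t)=\sum_{\gamma\in U(F)\bs G(F)}\lambda^-(\gamma y,t)\,.
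\end{equation}
To $\gamma$ we attach the isotropic subspace $\gamma^{-1}X$, and we denote by $\mathrm{ht}(\gamma)\geq1$ the height of its Pl\"ucker vector.

\begin{lemma}\label{Tail}
For all large $B$ and all $Y\geq1$,
\[ \sum_{\mathrm{ht}(\gamma)\geq Y}|\lambda^\pm(\gamma y,t)|\leq Q^C\,\|y\|^{C_B}\,t^{\pm B}\,Y^{C-B}\,.\]
The series converges locally uniformly in $y$ and $t$.
\end{lemma}

\textsc{Proof:} Let $\pm\RE s=B$. To bound $\ell_s^\pm(g)$ we may assume that $g=\mathbf m(a)k$ and that \eqref{Gauge} holds. In the integral, $x$ is confined to $a\HO^n$. For each $x$, the variable $h$ is confined to one coset of $H(\HO)$, on which $a(h)=a$ up to units. Therefore
\[ |\ell_s^\pm(g)|\leq(\Delta^S)^B\|a^S\|^C\,.\]
By \eqref{Decay}, $c_s^\pm(g)\ll_{A,B}(1+|s|)^{-2}\|a_S\|^{-A}$ for every $A$. Fix a large constant $\kappa$. We use \eqref{Gauge} and then write $\Delta^S=\Delta/\Delta_S$. This gives
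\[ |\lambda^\pm(g,t)|\ll_B Q^C\,t^{\pm B}\,\Delta(g)^{B-C}\,\|a(g)\|^{-\kappa}\,,\]
with $C$ independent of $B$.

The number $\Delta(g)^{-1}$ is comparable to the adelic norm of $g^{-1}(e_1\wedge\dots\wedge e_n)$. Hence $\Delta(\gamma y)\leq\|y\|^C/\mathrm{ht}(\gamma)$. Since $U(F)\bs U(\BA)$ is compact, each coset has a representative with $\|\gamma\|\leq(\|a(\gamma y)\|\,\|y\|)^C$. The number of $\gamma\in G(F)$ of norm at most $M$ is polynomial in $M$. So, if $\kappa$ is large, $\sum_\gamma\|a(\gamma y)\|^{-\kappa}$ converges locally uniformly and is at most $\|y\|^C$. \qed

\medskip

We can now define $c$. For $t_0>0$ and $a\in GL_n(F_S)$ put
\[ c(a)=\int_{\RE s=s_0}c_s^+(\mathbf m(a))\,L^S(1+2s,\pi,\wedge^2)\,|\det a|^{-s-(n+1)/2}\,t_0^s\,ds\,.\]
We claim that $c\neq0$ for some $t_0$. By Fourier inversion, it is enough to see that $c_s^+(\mathbf m(a))$ does not vanish for all $s$ and $a$. Its factors at $S_0$ are non-zero at the identity. Let $c_{s,\infty}^+$ be its archimedean factor, and let $W_\nu$ be the Jacquet integral of the spherical vector with parameter $\nu$. Then
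\[ \int_{U(F_\infty)\bs G(F_\infty)}c_{s,\infty}^+(g)W_\nu(g)\,dg=h^+(s,\nu)W_\nu(1)\,.\]
When $\nu$ is a large multiple of the half sum of the positive roots, the Jacquet integral concentrates at the identity, and so $W_\nu(1)\neq0$. Thus $c_{s,\infty}^+$ is not identically zero. By the Iwasawa decomposition it is determined by its values on the diagonal torus. This proves the claim, and we fix such a $t_0$.

From now on we take, for $g\in GL_n(\BA)$,
\[ y=\mathbf n(x)\mathbf m(g)\,,\qquad t=t_0|\det g|^{-1}\,,\]
with $x$ in a fixed compact subset of $\BA^n$ which maps onto $(F\bs\BA)^n$. Then $\|y\|$ and $t^{\pm1}$ are at most $\|g\|^C$.

\begin{lemma}\label{MainTerm}
The sum of $\lambda^+(\gamma y,t)$ over $\gamma\in U(F)\bs P(F)$ is equal, term by term, to
\[ \vol\big(H(\BA^S)\cap K(\Fq)\big)\,Q^{-n}\,|\det g|^{(n+1)/2}\;\Theta_g(x;g^S\Fq\HO^n)\,.\]
\end{lemma}

\textsc{Proof:} Let $a\in GL_n(\BA^S)$. Applying both sides to $e_0$, we see that $\mathbf n(x')h\in\mathbf m(a)K(\Fq)$ implies $x'\in a\Fq\HO^n$. For such $x'$ we have $\mathbf n(a^{-1}x')\in K(\Fq)$, and the condition becomes $h\in\mathbf m(a)K(\Fq)$. Hence
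\[ \ell_s^+(\mathbf m(a))=\vol\big(H(\BA^S)\cap K(\Fq)\big)\,f_s^+(\mathbf m(a))\int_{a\Fq\HO^n}\overline\psi(x'_n)\,dx'\,.\]
The last integral is $Q^{-n}|\det a|$ if the last row of $a$ has entries in $\Fq^{-1}\HO$, and is $0$ otherwise.

The cosets in question are those of $\mathbf m(\delta)$, with $\delta\in U_n(F)\bs GL_n(F)$, and $\mathbf m(\delta)y=\mathbf n(\delta x)\mathbf m(\delta g)$. If $\xi$ is the last row of $\delta$, the factor $\mathbf n(\delta x)$ contributes $\overline\psi(\xi x)$. Finally,
\[ |\det(\delta g)^S|=|\det g|\,|\det(\delta g)_S|^{-1}\,.\]
By our choice of $t$, the integral over $s$ therefore produces $|\det g|^{(n+1)/2}c((\delta g)_S)$. \qed

\begin{lemma}\label{Others}
If $\gamma\in P(F)$, then $\lambda^-(\gamma y,t)=0$. There is a constant $C_3$ with the following property. If $\gamma\notin P(F)$ and one of $\lambda^\pm(\gamma y,t)$ is non-zero, then $x$ has a non-zero $(R,\Fq)$-resonance with $R=(\mathrm{ht}(\gamma)\|g\|)^{C_3}$.
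\end{lemma}

\textsc{Proof:} Suppose that $\lambda^\pm(\gamma y,t)\neq0$. There is $k\in K(\Fq)$ such that $\gamma y^Sk$ has the form $\mathbf n(x')h$, or $\mathbf n(x')h\omega^S$, according to the sign. Hence
\begin{equation}\label{Sheet}
\gamma y^Ske_0\in\pm e_0+X(\BA^S)\,.
\end{equation}
If $\gamma\in P(F)$ and the sign is negative, this says that $ke_0\in-e_0+X(\BA^S)$. That is impossible, because $ke_0\equiv e_0$ modulo $\Fq$ and $2$ is a unit in $\CO_S$.

Suppose that $\gamma\notin P(F)$, so that $X'=\gamma^{-1}X$ is different from $X$. The contractions of its Pl\"ucker vector span $X'$. So there is an integral vector $w\in X'$, not in $X$, whose coordinates are at most $(2\,\mathrm{ht}(\gamma))^C$ at the infinite places. Every isotropic vector of $X^\perp=X+Fe_0$ lies in $X$. Hence $w\notin X^\perp$, and the restriction $\xi$ of $(w,\cdot)$ to $X$ is non-zero.

We have $y^Ske_0=e_0+x^S+r$ with $r\in y^S\Fq\HO^{2n+1}$. By \eqref{Sheet} this vector is orthogonal to $X'$. Therefore
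\[ \xi x^S+(w,e_0)=-(w,r)\,.\]
After multiplying $w$ by a positive integer at most $\|g\|^C$, we may assume that $(w,r)\in\Fq\HO$. At the places of $S$, both $\xi$ and $\xi x_S+(w,e_0)$ are at most $(\mathrm{ht}(\gamma)\|g\|)^C$. As $(w,e_0)\in F$, the row $\xi$ is a resonance. \qed

\medskip

\textsc{Proof of Theorem \ref{Main}:} We check the hypotheses of Proposition \ref{Criterion}. Choose a positive integer $d\leq\|g\|^C$ such that $dg^S$ is integral, and apply the preceding lemmas with $d\Fq$ in place of $\Fq$. The module $\CL=g^Sd\Fq\HO^n$ is contained in $\Fq\HO^n$. The factor in front of $\Theta_g(x;\CL)$ in Lemma \ref{MainTerm} is at least $(Q\|g\|)^{-C}$. So (a) follows from Lemma \ref{Tail} with $Y=1$.

Suppose now that $E(x,R,\Fq)=0$, and put $Y=R^{1/C_3}/\|g\|$. If $Y<1$, then \eqref{Small} follows from (a). Assume that $Y\geq1$, and let $x'\in x+\Fq\HO^n$. Then $E(x',R,d\Fq)=0$, and we may translate $x'$ by $F^n$ into our compact set. Consider the identity \eqref{Geom} for $y=\mathbf n(x')\mathbf m(g)$. By Lemma \ref{Others}, apart from the terms of Lemma \ref{MainTerm}, every non-zero term on either side has $\mathrm{ht}(\gamma)>Y$. Lemma \ref{Tail} then gives
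\[ |\Theta_g(x';\CL)|\leq Q^C\,\|g\|^{C_B}\,R^{(C-B)/C_3}\,.\]
We take the mean over $x'$. Since $B$ is arbitrarily large, we obtain (b). The theorem now follows from Proposition \ref{Criterion}. \qed

\end{document}
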